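\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathcal E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Gradient continuity for integrands which are singular across convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Lipschitz minimizers of $\int F(\nabla u)+fu\,dx$ when the Hessian of the
convex integrand $F$ has no upper bound in the direction normal to the level sets of a
convex function. We prove that $\nabla u$ is continuous in every dimension, with no
symmetry assumed of $F$, and that this fails in $\R^4$ for saddle shaped level sets, even
when $F$ is the maximum of two quadratic forms.
\end{abstract}

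\section{Introduction}

Our subject is the continuity of the gradient of a Lipschitz local minimizer of
\begin{equation}\label{e1.1}
\int_\Omega F(\nabla u)+fu\,dx,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $F:\R^n\to\R$ is convex, and
$f\in L^q_{loc}(\Omega)$ for some $q>n$. By the theorem of De Giorgi \cite{DG} and Nash,
$\nabla u$ is continuous when $D^2F$ lies between two positive constants. We will prove
that the upper bound may be dropped entirely in one direction, provided this direction is
normal to a family of convex hypersurfaces. In particular $F$ may have corners.

In the plane no upper bound is needed at all. This is due to De Silva and Savin \cite{DS},
and has been extended by Lacombe and Lamy \cite{LL}, Lacombe \cite{L}, and Lamy and Tione
\cite{LT}, who treat degeneracy along convex curves. Their arguments are two dimensional.
Mooney \cite{M} showed that in $\R^4$ the lower bound alone is not enough, and this leaves
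the problem of finding which failures of the upper bound are harmless in higher dimensions.

For $n\ge3$ the closest result is that of Colombo and Figalli \cite{CF} (see also
Santambrogio and Vespri \cite{SV}, Mooney \cite{M}, Strunk \cite{St} and the survey
\cite{M1}). Near each point, either $\nabla u$ is continuous or it stays close to the
convex hull of the set where ellipticity fails. Mooney \cite{M} goes inside the convex hull
when this set is finite and lies in a two dimensional plane. If $F$ has a corner along a
closed convex hypersurface, these theorems give no information about gradients in the
region it encloses. To our knowledge, continuity of $\nabla u$ has been open for $n\ge 3$
even in this case.

Such corners occur in optimal design. If two conductors with positive definite symmetric
tensors $A_1$, $A_2$ are to be mixed so as to minimize the compliance, the relaxation of
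Murat and Tartar \cite{MT} leads to
\begin{equation}\label{e1.2}
F(\xi)=\tfrac12\max\{A_1\xi\cdot\xi,\ A_2\xi\cdot\xi-\mu\},
\end{equation}
where $\mu$ is the price of the second material. The materials form a fine mixture only
where $\nabla u$ lies on the corner. For isotropic materials Casado-D\'{\i}az \cite{C} proved
Lipschitz and $H^2$ estimates for $u$.

Here are our hypotheses. Let $h:\R^n\to\R$ be convex, suppose that $D=\{h\le0\}$ is not
empty, and suppose $h\in C^2(\R^n\setminus D)$. Then $\nabla h\neq0$ outside $D$, and we
write $P(\xi)$ for the orthogonal projection onto $\nabla h(\xi)^\perp$. The Hessian of $F$
is a matrix valued measure. We assume that for each compact $K\subset\R^n\setminus D$ there
is a $\Lambda$ with
\begin{equation}\label{e1.3}
D^2F\ge\Lambda^{-1}I\,d\xi\quad\text{and}\quad \tr(P\,D^2F)\le\Lambda\,d\xi\qquad\text{on }K.
\end{equation}
On $D$ nothing but convexity is asked of $F$. A local minimizer is a function whose energy
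is not lowered by adding any $\varphi\in C_0^\infty(\Omega)$.

\begin{theorem}\label{T1}
Suppose $F$ satisfies \eqref{e1.3} and $u$ is a locally Lipschitz local minimizer of
\eqref{e1.1}. Then $H(\nabla u)$ has a continuous representative for every continuous $H$
which vanishes on $D$. If $D$ is a single point, or if $F$ is $C^2$ with $D^2F>0$ in a
neighborhood of $D$, then $u\in C^1(\Omega)$.
\end{theorem}

If $D^2F$ is bounded in all directions outside $D$, the first assertion is the theorem of
\cite{CF}. In the following cases it is not, and we obtain $u\in C^1$.
\begin{itemize}
\item[(a)] $F$ is uniformly convex, and is $C^{1,1}$ on each side of the boundary of a
bounded convex $C^2$ domain. Take for $h$ the gauge of the domain about an interior point.
\item[(b)] $F=F_0+G(h)$, where $h$ is such a gauge, $F_0$ is uniformly convex and $C^{1,1}$,
and $G$ is any convex nondecreasing function. The corners of $G$ may be dense, and then $F$
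is uniformly elliptic on no open set.
\item[(c)] $F$ is given by \eqref{e1.2} with $A_1\le A_2$ and $\mu>0$. Take
$h(\xi)=(A_2-A_1)\xi\cdot\xi$.
\end{itemize}

The convexity of $h$ cannot be omitted, and neither can the ordering of the materials in
\eqref{e1.2}. The integrand in the next theorem has the form $F_0+G(h)$ with
$h=|\xi'|^2-|\xi''|^2$.

\begin{theorem}\label{T2}
For $\xi=(\xi',\xi'')\in\R^2\times\R^2$ set
\[
F(\xi)=\tfrac12\max\{\lambda|\xi'|^2+|\xi''|^2,\ |\xi'|^2+\lambda|\xi''|^2\}.
\]
If $\lambda$ is large, then $\int F(\nabla u)\,dx$ has a Lipschitz local minimizer on
$\R^4$ which is not differentiable at the origin.
\end{theorem}

This example has the same symmetry as that of \cite{M}, where the integrand is built from
the minimizer by an extension argument. We do not know whether the convexity of $h$ is
needed when $n=3$.

The obstacle to De Giorgi's method is that the unbounded eigenvalue of $D^2F$ multiplies the
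gradient of the cutoff function. We avoid it with cutoffs which depend on $x$, $u$ and
$\nabla u$. Section 2 contains the resulting energy estimates. Suitable cutoffs exist unless
the graph of a blow-up of $u$ contains a certain kind of half line. In section 3 we show
that such a blow-up is linear, and in section 4 we show that there must be one.
Section 5 completes the proof of Theorem \ref{T1}, and section 6 gives the example.

We use the classical theory of uniformly elliptic equations and De Giorgi classes as it is
found in \cite{G}. We write $B_r$ for the ball of radius $r$ about $0$, and $C$, $c$ for
positive constants whose values may change.

\section{Energy Estimates}

We prove two estimates for smooth solutions, neither of which depends on the largest
eigenvalue of $D^2F$.

Fix $L,M>0$ and set $K=\{|\xi|\le L+1,\ h(\xi)\ge M/2\}$. In this section $F$ is smooth and
convex, $|\nabla F|\le\Lambda$ on $B_{L+1}$, and for $\xi\in K$
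\begin{equation}\label{e2.1}
D^2F(\xi)\ge\Lambda^{-1}I,\qquad D^2F(\xi)p\cdot p\le\Lambda|p|^2\quad\text{if }p\perp\nabla h(\xi).
\end{equation}
The function $u$ is smooth in a ball $B_R$, $R\ge2$, and
\[
\dv\nabla F(\nabla u)=f,\qquad |\nabla u|\le L,\qquad \|f\|_{L^q(B_R)}\le1 .
\]
Constants may depend on $n,q,h,L,M,\Lambda$. Put $\sigma=\nabla F(\nabla u)$ and
$A=D^2F(\nabla u)$. For a unit vector $e$ we have $A\nabla u_e=\partial_e\sigma$, so that
\begin{equation}\label{e2.2}
\int A\nabla u_e\cdot\nabla\varphi\,dx=\int f\,\partial_e\varphi\,dx
\end{equation}
for Lipschitz $\varphi$ with compact support. Fix $\chi$ with
$\frac q{q-2}<\chi<\frac n{n-2}$, the last number being $\infty$ if $n=2$. Then
$H^1(B_1)\subset L^{2\chi}(B_1)$.

In the first estimate we integrate by parts onto the bounded field $\sigma$, much as one
does with the latent heat in the Stefan problem \cite{CE}.

\begin{theorem}\label{T2.1}
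There are $c,\beta>0$ with the following property. Suppose $l\in\R$, $0<\delta\le1$, and
$h(\nabla u)\ge M/2$ on $B_1\cap\{l<u_e<l+\delta\}$. If $|B_1\cap\{u_e>l\}|\le c\delta^\beta$,
then $u_e\le l+\delta$ in $B_{1/2}$.
\end{theorem}

\begin{proof}
Set $\rho_i=\frac12+2^{-i-1}$, $l_i=l+\delta(1-2^{-i})$ and
$y_i=|B_{\rho_i}\cap\{u_e>l_i\}|$. Let $w=\min\{(u_e-l_i)_+,2^{-i-1}\delta\}$ and let
$\zeta\in C_0^\infty(B_{\rho_i})$ be a standard cutoff equal to $1$ on $B_{\rho_{i+1}}$.
Take $\varphi=\zeta^2w$ in \eqref{e2.2} and integrate by parts in the term containing
$\nabla\zeta^2$. This gives
\[
\int\zeta^2A\nabla w\cdot\nabla w\,dx
=\int\sigma\cdot\partial_e(w\nabla\zeta^2)\,dx+\int f\,\partial_e(\zeta^2w)\,dx .
\]
We have $A\ge\Lambda^{-1}I$ a.e.\ where $\nabla w\ne0$. By Young's and H\"older's inequalities,
\[
\int|\nabla(\zeta w)|^2dx\le C\int_{B_{\rho_i}\cap\{u_e>l_i\}}(4^i+f^2)\,dx\le C4^iy_i^{1-2/q}.
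\]
Sobolev's inequality now yields $y_{i+1}\le(C16^i\delta^{-2})^\chi y_i^{1+\theta}$, where
$1+\theta=\chi(1-2/q)>1$. Hence $y_i\to0$ if $y_0\le c\delta^{2\chi/\theta}$.
\end{proof}

The factor $\delta^\beta$ prevents us from iterating this estimate in the usual way. The next
one has the right homogeneity in $\delta$. For $0<\delta\le\min\{1,M/2\}$ set
\[
v=h(\nabla u),\qquad w_\delta=(v-M+\delta)_+ .
\]
Where $v>0$ set
\[
N=\nabla h(\nabla u),\qquad S=\sum_{i,k}h_{ik}(\nabla u)\,A\nabla u_i\cdot\nabla u_k\ \ge0,
\]
and define the energy density, which is zero where $w_\delta=0$, by
\[
\E_\delta=A\nabla w_\delta\cdot\nabla w_\delta+w_\delta S .
\]
Finally, for $\xi\notin D$ put
\[
V(\xi)=\big(\nabla h(\xi),\ \xi\cdot\nabla h(\xi)\big)\in\R^{n+1}.
\]
Thus $V(\nabla u)$ is the tangent vector to the graph of $u$ which lies over $N$. Our cutoffs
are functions $\eta(Z,V)$ of a point $Z=(x,z)\in\R^{n+1}$ and a vector $V\in\R^{n+1}$.

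\begin{theorem}\label{T2.2}
We have
\begin{equation}\label{e2.3}
\int_{B_1}\E_\delta\,dx\le C .
\end{equation}
Suppose in addition that $v\le M+\delta$ in $B_R$. Let
$\eta\in C_0^\infty(B_R\times\R\times\R^{n+1})$, and suppose that at every point
$(Z,V)=\big((x,u(x)),V(\nabla u(x))\big)$ with $w_\delta(x)>0$ we have
\begin{equation}\label{e2.4}
V\cdot\nabla_Z\eta=0,\qquad\text{and}\qquad \eta\ge1\ \text{ if }x\in B_1 .
\end{equation}
Then, with a constant which also depends on $\eta$ and $R$, but not on $\delta$,
\begin{equation}\label{e2.5}
\begin{aligned}
\int_{B_1}\E_\delta\,dx\le{}& C\delta^2|B_R\cap\{w_\delta>0\}|+C\delta\int_{B_R}\E_\delta\,dx\\
&+C\|f\|_{L^2(B_R)}\Big(1+\int_{B_R}\E_\delta\,dx\Big)^{1/2}.
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
We drop the subscript $\delta$. All pointwise statements refer to the set $\{w>0\}$, on which
$\nabla u\in K$. Since $(D^2h)^2\le C\,D^2h$ on $K$,
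\begin{equation}\label{e2.6}
\Lambda^{-1}|DN|^2\le\sum_iA\nabla N_i\cdot\nabla N_i\le CS,
\qquad\text{and so}\qquad |D(wN)|\le C\E^{1/2}.
\end{equation}
Take $e=e_i$ and $\varphi=\zeta^2wN_i$ in \eqref{e2.2}, and sum over $i$. Because
$\sum_iN_i\nabla u_i=\nabla w$, we obtain
\begin{equation}\label{e2.7}
\int\zeta^2\E\,dx+\int wA\nabla w\cdot\nabla\zeta^2\,dx=\int f\dv(\zeta^2wN)\,dx .
\end{equation}

First let $\zeta\in C_0^\infty(B_2)$ equal $1$ on $B_1$. The second integral in \eqref{e2.7} is
\[
\sum_i\int wN_i\,\partial_i\sigma\cdot\nabla\zeta^2\,dx
=-\sum_i\int\sigma\cdot\partial_i(wN_i\nabla\zeta^2)\,dx .
\]
By \eqref{e2.6}, this and the right side of \eqref{e2.7} are at most
$C+C(\int\zeta^2\E\,dx)^{1/2}$ in absolute value. This proves \eqref{e2.3}.

Now let $\zeta(x)=\eta\big((x,u(x)),V(\nabla u(x))\big)$. Then
\[
\nabla\zeta=p+\sum_{i=1}^n\eta_{V_i}\nabla N_i+\eta_{V_{n+1}}\Big(\nabla w+\sum_{i=1}^nu_i\nabla N_i\Big),
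\qquad p=\nabla_x\eta+\eta_z\nabla u .
\]
By \eqref{e2.4}, $p\cdot N=V\cdot\nabla_Z\eta=0$. Hence $Ap\cdot p\le C$ by \eqref{e2.1}.
Together with \eqref{e2.6} this gives
$A\nabla\zeta\cdot\nabla\zeta\le C(1+S+A\nabla w\cdot\nabla w)$. Since $w\le2\delta$,
\[
w^2A\nabla\zeta\cdot\nabla\zeta\le C\delta^2+C\delta\E,
\qquad |\dv(\zeta^2wN)|\le C(1+\E^{1/2}).
\]
Insert these in \eqref{e2.7} and use
$|wA\nabla w\cdot\nabla\zeta^2|\le\frac12\zeta^2\E+2w^2A\nabla\zeta\cdot\nabla\zeta$
to get \eqref{e2.5}.
\end{proof}

\section{A blow-up which contains a ray is linear}

In this section and the next we study a sequence of smooth solutions near the origin.

Let $F_j$ be smooth convex functions which converge locally uniformly to $F_\infty$ and
satisfy \eqref{e2.1} on each compact subset of $\R^n\setminus D$, uniformly for large $j$.
Let $u_j\in C^\infty(B_1)$ converge uniformly to $u$, with
\begin{equation}\label{e3.1}
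\dv\nabla F_j(\nabla u_j)=f_j,\qquad|\nabla u_j|\le L,\qquad\sup_j\|f_j\|_{L^q(B_1)}<\infty .
\end{equation}
Define
\begin{equation}\label{e3.2}
M=\lim_{r\to0}\ \limsup_{j\to\infty}\ \sup_{B_r}h(\nabla u_j),
\end{equation}
and assume that $M>0$. Then $\Sigma=\{|\xi|\le L,\ h(\xi)=M\}$ is compact and not empty. For
some $\kappa>0$ its $2\kappa$-neighborhood lies in the set $K$ of section 2. Consequently
\begin{equation}\label{e3.3}
(\nabla F_j(\xi)-\nabla F_j(\tilde\xi))\cdot(\xi-\tilde\xi)\ge c|\xi-\tilde\xi|^2
\quad\text{if }\dist(\xi,\Sigma)\le\kappa,\ |\tilde\xi|\le L,
\end{equation}
since a fixed fraction of the segment from $\xi$ to $\tilde\xi$ lies in $K$.

Set
\[
U_{r,j}(x)=\frac{u_j(rx)-u(0)}r,\qquad d=d(r,j)=r+\frac1j+\frac{\|u_j-u\|_\infty}r .
\]
The function $U_{r,j}$ solves the equation for $F_j$ with right side $rf_j(rx)$. As $d\to0$,
this right side tends to $0$ in $L^q(B_R)$ for each $R$, because $q>n$, and
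\begin{equation}\label{e3.4}
\limsup_{d\to0}\ \sup_{B_R}h(\nabla U_{r,j})\le M .
\end{equation}
A \emph{blow-up} is a locally uniform limit $U$ of functions $U_{r,j}$ with $d\to0$.
Equivalently, it is a limit of $(u(rx)-u(0))/r$ along a sequence $r\to0$. The blow-ups form a
compact subset of $C_{loc}(\R^n)$, and each satisfies $|\nabla U|\le L$ and $h(\nabla U)\le M$
a.e. We say that $U$ \emph{contains a ray} if its graph contains a half line parallel to
$V(\xi)$ for some $\xi\in\Sigma$.

Rays of this kind are familiar from elastic-plastic torsion \cite{BS}. The proof below follows
the pattern of the splitting theorems of geometry \cite{CG}: the functions $U^\pm$ play the
part of Busemann functions.

\begin{theorem}\label{T3.1}
If a blow-up $U$ contains a ray, then $U(x)=\xi_0\cdot x$ for some $\xi_0\in\Sigma$.
\end{theorem}

\begin{proof}
Let $V(\xi)=(\nu,s)$ be parallel to the ray. Replacing $u_j(x)$ by $-u_j(-x)$ if necessary,
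we may suppose that $U(x_0+t\nu)=U(x_0)+ts$ for all $t\ge0$.

Since $h(\tilde\xi)\ge M+\nu\cdot\tilde\xi-s$ for all $\tilde\xi$, we have
$\nu\cdot\nabla U\le s$ a.e. The same inequality shows that $h=M$ and $\nabla h=\nu$ on the
compact convex set
\[
\Phi=\{|\tilde\xi|\le L:\ h(\tilde\xi)\le M,\ \nu\cdot\tilde\xi=s\}.
\]
The functions $U(x+t\nu)-ts$ are $L$-Lipschitz in $x$, nonincreasing in $t$, and equal to
$U(x_0)$ at $x_0$ for $t\ge0$. As $t\to\infty$ they converge to a function $U^+$ with
\[
U^+\le U,\qquad U^+(x_0)=U(x_0),\qquad U^+(x+t\nu)=U^+(x)+ts .
\]
In particular $\nabla U^+\in\Phi$ a.e.

\medskip
\emph{Step 1: $U^+$ is affine.} We begin with Minty's argument. Suppose $W_k\to W$ locally
uniformly, $|\nabla W_k|\le L$, the convex functions $G_k$ converge locally uniformly to
$F_\infty$, and $\sigma_k\in\partial G_k(\nabla W_k)$ a.e.\ with $\dv\sigma_k\to0$ in
$L^2_{loc}$. Along a subsequence $\sigma_k$ has a weak$^*$ limit $\sigma$, and $\dv\sigma=0$.
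Integration by parts shows that $\sigma_k\cdot\nabla W_k\to\sigma\cdot\nabla W$ as
distributions. By lower semicontinuity we may then pass to the limit in
$G_k(\nabla W_k)+\sigma_k\cdot(p-\nabla W_k)\le G_k(p)$, $p\in\R^n$. Hence
$\sigma\in\partial F_\infty(\nabla W)$ a.e. Apply this first to the sequence which defines $U$,
and then to the translates of $U$. We obtain a bounded field $\sigma$ with
\[
\dv\sigma=0,\qquad\sigma\in\partial F_\infty(\nabla U^+)\ \text{ a.e.}
\]

Let $\xi_1\in\Phi$ and let $e\perp\nu$ be a unit vector. By the implicit function theorem there
is a curve $\gamma(t)=\xi_1+te-\psi(t)\nu$, $|t|\le t_0$, in $K\cap\{h=M\}$ with
$\psi(0)=\psi'(0)=0$ and $|\psi''|\le C$. Here $t_0$ and $C$ do not depend on $\xi_1$ or $e$. As
$\gamma'\perp\nabla h(\gamma)$, \eqref{e2.1} gives $(F_j\circ\gamma)''\le C$. The $F_j$ are
uniformly Lipschitz on bounded sets, and therefore
\[
F_\infty(\xi_1+te)+F_\infty(\xi_1-te)-2F_\infty(\xi_1)\le Ct^2 .
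\]
It follows that all elements of $\partial F_\infty(\xi_1)$ have the same projection $a(\xi_1)$
on $\nu^\perp$, and that
\[
0\le F_\infty(\xi_1+p)-F_\infty(\xi_1)-a(\xi_1)\cdot p\le C|p|^2
\qquad\text{for }p\perp\nu,\ |p|\le t_0 .
\]
Let $\xi_2\in\Phi$ with $\rho=|\xi_1-\xi_2|\le t_0/2$. The upper bound at $\xi_2+\rho e$ and the
lower bound at $\xi_2$ give
\[
\rho\,a(\xi_2)\cdot e\le F_\infty(\xi_2+\rho e)-F_\infty(\xi_2)\le\rho\,a(\xi_1)\cdot e+4C\rho^2 .
\]
Thus $a$ is Lipschitz on $\Phi$. It is strongly monotone there by the lower bound in \eqref{e2.1}.

Use orthonormal coordinates $(x',t)$ with the $t$ axis in the direction of $\nu$. The field
$a(\nabla U^+)$ does not depend on $t$. Test $\dv\sigma=0$ with $\varphi(x')\zeta(t/T)$, divide
by $T$ and let $T\to\infty$ to find $\dv_{x'}a(\nabla U^+)=0$. So for each $y\in\R^{n-1}$, the
bounded function $W(x')=U^+(x'+y,0)-U^+(x',0)$ satisfies an equation $\dv Q=0$ on $\R^{n-1}$ with
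$Q\cdot\nabla W\ge c|\nabla W|^2$ and $|Q|\le C|\nabla W|$. By De Giorgi's H\"older estimate on
large balls, $W$ is constant. Hence $U^+$ is affine, with gradient $\xi_0\in\Phi\subset\Sigma$.

\medskip
\emph{Step 2: $U=U^+$ on the whole line $x_0+\R\nu$.} We use a barrier of Hopf type. If the claim
is false, we may translate the coordinates so that $x_0=(0,T)$ with $T>0$, and $U>U^+$ on a disc
$\{|x'|\le\rho,\ t=0\}$. Set
\[
\phi=1-\frac t{2T}-\frac{|x'|^2}{\rho^2},\qquad O=\{t>0,\ \phi>0\},\qquad
b=U^++\varepsilon(e^{\alpha\phi}-1).
\]
The set $O$ is bounded and contains $x_0$. For $\tilde\xi$ near $\xi_0$ write
$A=D^2F_j(\tilde\xi)$ and $\mathbf n=\nabla h(\tilde\xi)/|\nabla h(\tilde\xi)|$. If $\tilde\xi$
is near enough, $|\nabla\phi\cdot\mathbf n|\ge1/(4T)$ in $O$. From
$(\nabla\phi\cdot\mathbf n)\mathbf n=\nabla\phi-P\nabla\phi$ and \eqref{e2.1} we get
\[
\tr A\le A\mathbf n\cdot\mathbf n+(n-1)\Lambda\le C(A\nabla\phi\cdot\nabla\phi+1)
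\le CA\nabla\phi\cdot\nabla\phi .
\]
We may therefore fix $\alpha$, independent of $j$, so that
$\alpha A\nabla\phi\cdot\nabla\phi+\tr(AD^2\phi)\ge0$ in $O$ for all such $\tilde\xi$. Then fix
$\varepsilon>0$ so small that $\nabla b$ stays in this neighborhood of $\xi_0$,
$|\nabla b-\xi_0|\le\kappa$, and $b\le U$ on $\partial O$. With these choices
$\dv\nabla F_j(\nabla b)\ge0$ in $O$.

Let $U_k=U_{r_k,j_k}\to U$, with right sides $g_k$, and let $\tau>0$. For large $k$ the function
$\varphi_k=(b-U_k-\tau)_+$ has compact support in $O$. By \eqref{e3.3},
\[
c\int_O|\nabla\varphi_k|^2dx\le\int_O\big(\nabla F_{j_k}(\nabla b)-\nabla F_{j_k}(\nabla U_k)\big)
\cdot\nabla\varphi_k\,dx\le\int_Og_k\varphi_k\,dx\to0 .
\]
Hence $b\le U+\tau$ in $O$ for every $\tau>0$. This is impossible, since $b(x_0)>U(x_0)$.

\medskip
By Step 2 we may also let $t\to-\infty$ in $U(x+t\nu)-ts$. The limit $U^-$ is affine by the
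argument of Step 1. We have $U^+\le U\le U^-$, with equality at $x_0$, and so the three functions
coincide.
\end{proof}

\begin{theorem}\label{T3.2}
If $\xi_0\cdot x$ is a blow-up and $\xi_0\in\Sigma$, then
\[
\lim_{r\to0}\ \limsup_{j\to\infty}\ \sup_{B_r}|\nabla u_j-\xi_0|=0 .
\]
\end{theorem}

\begin{proof}
Let $r_k\to0$ be a sequence which produces this blow-up. If the conclusion fails, there are
$\varepsilon>0$ and $j_k$ such that $d(r_k,j_k)\to0$ and $U_k=U_{r_k,j_k}$ satisfies
$\sup_{B_{1/4}}|\nabla U_k-\xi_0|>\varepsilon$. Test the equation for $U_k$ with
$\zeta(U_k-\xi_0\cdot x)$, where $\zeta\ge0$ is a fixed cutoff. By \eqref{e3.3} and uniform
convergence, $\nabla U_k\to\xi_0$ in $L^2(B_1)$.

Let $\nu=\nabla h(\xi_0)$, $e=-\nu/|\nu|$, and let $\delta>0$ be small. Wherever
$\partial_eU_k\le\xi_0\cdot e+2\delta$, convexity gives $h(\nabla U_k)\ge M-2\delta|\nu|\ge M/2$.
So Theorem \ref{T2.1} applies with $l=\xi_0\cdot e+\delta$ for large $k$, and shows that
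$h(\nabla U_k)\ge M/2$ throughout $B_{1/2}$. We may now apply it, rescaled to $B_{1/2}$, in each
direction $\pm e_i$. We find $|\nabla U_k-\xi_0|\le2\sqrt n\,\delta$ in $B_{1/4}$ for large $k$,
a contradiction.
\end{proof}

\section{Some blow-up contains a ray}

We keep the hypotheses of section 3, including $M>0$.

\begin{theorem}\label{T4.1}
At least one blow-up contains a ray.
\end{theorem}

\begin{proof}
Suppose that none does. Form $v$, $N$, $w_\delta$ and $\E_\delta$ from $U_{r,j}$ as in section 2,
and set
\[
Y(\delta)=\limsup_{d\to0}|B_1\cap\{w_\delta>0\}|,\qquad
I(\delta)=\limsup_{d\to0}\int_{B_1}\E_\delta\,dx .
\]
By \eqref{e2.3}, $I(\delta)$ is finite. Replacing $r$ by $Rr$, we see that for $R\ge1$ the
corresponding upper limits over $B_R$ are at most $R^nY(\delta)$ and $R^{n-2}I(\delta)$.

\medskip
\emph{Step 1: construction of the cutoffs.} Let $U$ be a blow-up and $\Gamma$ its graph. Let
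$Z_0\in\Gamma$ and $V_0\in V(\Sigma)$. As $U$ contains no ray, there are $t_1<0<t_2$ such that
$Z_0+t_1V_0$ and $Z_0+t_2V_0$ do not lie in $\Gamma$. Define
\[
\eta_0(Z,V)=\varphi(Z-tV,V)\,\psi(t),\qquad t=\frac{(Z-Z_0)\cdot V}{|V|^2}.
\]
Here $\varphi\ge0$ is smooth, equals $2$ at $(Z_0,V_0)$, and is supported in a small neighborhood
of that point, while $\psi\ge0$ is smooth, equals $1$ on $[t_1,t_2]$, and is supported in a
slightly larger interval. The operator $V\cdot\nabla_Z$ takes $t$ to $1$ and $Z-tV$ to $0$. Thus
\[
V\cdot\nabla_Z\eta_0=\varphi(Z-tV,V)\,\psi'(t).
\]
On the support of this function $Z$ is close to $Z_0+t_1V_0$ or to $Z_0+t_2V_0$, and hence is at a
positive distance from $\Gamma$. Moreover $\eta_0>1$ near $(Z_0,V_0)$.

Add finitely many such functions. We get a smooth $\eta$ with compact support such that
$V\cdot\nabla_Z\eta=0$ whenever $Z$ is near $\Gamma$, and $\eta>1$ on the compact set
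$\{(x,U(x)):|x|\le1\}\times V(\Sigma)$. Both properties persist if $U$ is replaced by any function
in some neighborhood of $U$ in $C_{loc}$, and $V(\Sigma)$ by some neighborhood of $V(\Sigma)$.

Finitely many of these neighborhoods cover the compact set of all blow-ups, and $U_{r,j}$ lies in
one of them when $d$ is small. Choose $R\ge2$ so that the corresponding cutoffs are all supported
in $|x|<R$. If $|\xi|\le L$ and $|h(\xi)-M|\le\delta$ with $\delta$ small, then $V(\xi)$ is near
$V(\Sigma)$. In view of \eqref{e3.4}, there is thus a $\delta_0>0$ with the following property: for
each $\delta\le\delta_0$ and all sufficiently small $d$, one of our finitely many cutoffs satisfies
\eqref{e2.4} for $U_{r,j}$. Letting $d\to0$ in \eqref{e2.5} gives
$I(\delta)\le C\delta^2Y(\delta)+C\delta I(\delta)$, with $C$ independent of $\delta$. Since
$I(\delta)$ is finite, for all small $\delta$
\begin{equation}\label{e4.1}
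I(\delta)\le C\delta^2Y(\delta).
\end{equation}

\medskip
\emph{Step 2: $Y(\delta)\to0$ as $\delta\to0$.} If not, then since $Y$ is nondecreasing,
$Y(\delta)>\theta>0$ for all $\delta$. For large $m$ set
\[
\psi_m=\frac1m\sum_{i=m+1}^{2m}\min\{1,2^{i+1}w_{2^{-i}}\}.
\]
At almost every point at most one term has a nonzero gradient. Also $w_{2^{-m}}\ge2^{-m-1}$ where
$\psi_m>0$. So by \eqref{e2.6},
\[
|\nabla\psi_m|^2+|D(\psi_mN)|^2\le\frac C{m^2}\sum_{i=m+1}^{2m}4^i\E_{2^{-i}}+C2^m\E_{2^{-m}} .
\]
Note that $\psi_m=1$ where $w_{2^{-2m-1}}>0$. Using \eqref{e4.1}, we can choose $U_m=U_{r_m,j_m}$
with $d\le1/m$ for which $|B_1\cap\{\psi_m=1\}|>\theta$ and
\[
\int_{B_\rho}|\nabla\psi_m|^2+|D(\psi_mN)|^2\,dx\le\frac{C\rho^{n-2}}m,\qquad\rho=1,\dots,m .
\]
Along a subsequence, $U_m$ converges to a blow-up $U$, and by Poincar\'e's inequality $\psi_m$ and
$\psi_mN$ converge a.e.\ in $\R^n$ to constants. The first constant must be $1$; call the second
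$\nu$. Then $h(\nabla U_m)\to M$ and $\nabla h(\nabla U_m)\to\nu$ a.e.

So for a.e.\ $x$, every limit point $\xi$ of $\nabla U_m(x)$ lies in $\Sigma$ and has
$\nabla h(\xi)=\nu$. By convexity, $\xi\cdot\nu$ is the maximum $s$ of $\tilde\xi\cdot\nu$ over
$\{h(\tilde\xi)\le M\}$, and this does not depend on $\xi$. Hence $\nu\cdot\nabla U=s$ a.e. The
graph of $U$ is then a union of lines parallel to $(\nu,s)\in V(\Sigma)$, contrary to our assumption.

\medskip
\emph{Step 3: conclusion.} By \eqref{e3.4} and \eqref{e4.1},
$\limsup_{d\to0}\|w_\delta\|^2_{H^1(B_1)}\le C\delta^2Y(\delta)$. Since $w_\delta\ge\delta/2$ where
$w_{\delta/2}>0$, Sobolev's inequality gives
\[
Y(\delta/2)\le CY(\delta)^\chi .
\]
By Step 2 there is then a $\delta_1$ with $Y(2^{-i}\delta_1)\le C2^{-\chi^i}$ for all $i$. Thus
$Y(\delta)$ tends to zero faster than any power of $\delta$.

Let $L_h\ge1$ be a Lipschitz constant for $h$ on $\overline B_L$, and put $\delta'=\delta/(2L_h)$.
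Fix $\delta$ so small that $Y(\delta)<\min\{c(\delta')^\beta,|B_1|\}$, with $c,\beta$ as in Theorem
\ref{T2.1}. There is an $r>0$ such that $|B_1\cap\{w_\delta>0\}|$ obeys the same bound for $U_{r,j}$
and all large $j$. In particular the compact convex set
$\mathcal C=\{|\xi|\le L,\ h(\xi)\le M-\delta\}$ is not empty. For a unit vector $e$ let
$l(e)=\max_{\xi\in\mathcal C}\xi\cdot e$. Then
$\{\partial_eU_{r,j}>l(e)\}\subset\{w_\delta>0\}$, and Theorem \ref{T2.1} gives
\[
\partial_eU_{r,j}\le l(e)+\delta'\quad\text{in }B_{1/2},\ \text{ for every }e .
\]
This says that $\dist(\nabla U_{r,j},\mathcal C)\le\delta'$. Hence $h(\nabla u_j)\le M-\delta/2$ in
$B_{r/2}$ for all large $j$, which contradicts \eqref{e3.2}.
\end{proof}

\section{$H(\nabla u)$ is continuous}

It remains to approximate a minimizer by smooth solutions. As minimizers need not be unique, we
add a penalty term, as is done in \cite{CF}.

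\begin{proof}[Proof of Theorem \ref{T1}]
Fix a point of $\Omega$. After a translation and a dilation it is the origin, $B_4\subset\Omega$,
and $|\nabla u|\le L_0$ in $B_3$. Let $F^j$, $f^j$, $u^j$ denote standard mollifications at scale
$1/j$.

The $F^j$ satisfy \eqref{e2.1} on compact subsets of $\R^n\setminus D$, uniformly for large $j$. The
lower bound is clear. For the upper bound, let $p\perp\nabla h(\xi)$ be a unit vector. As $P$ is
locally Lipschitz, $|p-P(\tilde\xi)p|\le C/j$ when $|\tilde\xi-\xi|\le1/j$. Since $D^2F\ge0$,
\eqref{e1.3} gives
\[
D^2F^j(\xi)p\cdot p\le2\Lambda+Cj^{-2}\Delta F^j(\xi)\le2\Lambda+Cj^{-1},
\]
where the last inequality holds because $F$ is locally Lipschitz.

Next we make the integrand quadratic at infinity. Let
$Q(\xi)=k_0\big(|\xi|^2-(L_0+\frac32)^2\big)$, with $k_0$ so large that $Q\le F-2$ for
$|\xi|\le L_0+1$ and $Q\ge F+2$ for $L_0+2\le|\xi|\le L_0+3$. Let $\vartheta$ be smooth and convex
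with $\vartheta(t)=|t|$ for $|t|\ge1$. Define
\[
F_j=\frac{|\xi|^2}j+
\begin{cases}\frac12\big(F^j+Q+\vartheta(F^j-Q)\big)&\text{if }|\xi|<L_0+3,\\[2pt]
Q&\text{if }|\xi|>L_0+2 .\end{cases}
\]
For large $j$ the two formulas agree where both apply. The Hessian of the first is a convex
combination of $D^2F^j$ and $D^2Q$, plus the bounded nonnegative matrix
$\frac12\vartheta''\,\nabla(F^j-Q)\otimes\nabla(F^j-Q)$. So the $F_j$ have the properties required
in section 3. Their limit $F_\infty$ equals $F$ on $B_{L_0+1}$, and
$|F_j-F_\infty|\le C(1+|\xi|^2)/j$.

Let $J(W)=\int_{B_2}F_\infty(\nabla W)+fW\,dx$. For $\varphi\in C_0^\infty(B_2)$ the convex function
$t\mapsto J(u+t\varphi)$ has a local minimum at $0$. Hence $u$ minimizes $J$ in $u+H^1_0(B_2)$. Let
$u_j$ minimize
\[
\int_{B_2}F_j(\nabla W)+f^jW+\Big(\sqrt{1+(W-u^j)^2}-1\Big)\,dx
\]
in the same class. Each $F_j$ is smooth and uniformly elliptic, so $u_j$ is smooth in $B_2$. It
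solves $\dv\nabla F_j(\nabla u_j)=f_j$ with $|f_j-f^j|\le1$. Comparison with $u$ shows that $u_j$ is
bounded in $H^1(B_2)$ and that
\[
J(u_j)+\int_{B_2}\Big(\sqrt{1+(u_j-u^j)^2}-1\Big)dx\le J(u)+o(1).
\]
Since $J(u)\le J(u_j)$, we conclude that $u_j\to u$ in $L^1(B_2)$.

If $l\ge L_0+2$, then $D^2F_j(\nabla u_j)=2(k_0+1/j)I$ on $\{\partial_eu_j>l\}$. So \eqref{e2.2}
gives, for $W=(\partial_eu_j-l)_+$ and $\zeta\in C_0^\infty(B_2)$,
\[
\int\zeta^2|\nabla W|^2dx\le C\int W^2|\nabla\zeta|^2dx+C\int_{\{W>0\}}\zeta^2f_j^2\,dx .
\]
As $q>n$, the local boundedness theorem for De Giorgi classes \cite[Chapter 7]{G} bounds
$\sup_{B_1}\partial_eu_j$ in terms of $L_0$, $\|\nabla u_j\|_{L^2(B_2)}$ and $\|f_j\|_{L^q(B_2)}$.
Thus \eqref{e3.1} holds for some $L$, and $u_j\to u$ uniformly in $B_1$.

Define $M$ by \eqref{e3.2}. If $M>0$, Theorems \ref{T4.1}, \ref{T3.1} and \ref{T3.2} show that
$\nabla u$ has an essential limit at the origin. If $M\le0$, then for every $\tau>0$ the gradient
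$\nabla u$ lies in the compact convex set $\{|\xi|\le L,\ h(\xi)\le\tau\}$ a.e.\ in some ball about
the origin, so $H(\nabla u)$ has essential limit $0$ there. In either case $H(\nabla u)$ has an
essential limit at the chosen point. A function with an essential limit at every point agrees
a.e.\ with this limit, and the limit is continuous.

If $D=\{\xi_0\}$, take for $H$ the components of $\xi-\xi_0$. If $F$ is $C^2$ with $D^2F>0$ near
$D$, then in the case $M\le0$ the equation is uniformly elliptic near the origin, and $\nabla u$ is
continuous there by the classical theory. Under either hypothesis, $u\in C^1(\Omega)$.
\end{proof}

\section{The convexity of $h$ is needed}

We construct a minimizer which is homogeneous of degree one.

\begin{proof}[Proof of Theorem \ref{T2}]
Write $x=(y,z)\in\R^2\times\R^2$, $r=|y|$ and $s=|z|$. By convexity, a Lipschitz function $u$ is a
local minimizer if there is a bounded field $\sigma\in\partial F(\nabla u)$ with $\dv\sigma=0$. We
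look for $u=u(r,s)$ and $\sigma=(a\,y/r,\,-b\,z/s)$, for which the equation reads
\begin{equation}\label{e6.1}
a_r+\frac ar-b_s-\frac bs=0 .
\end{equation}
We define $u$, $a$, $b$ for $s\le r$, and extend them by $u(r,s)=-u(s,r)$ and $a(r,s)=b(s,r)$.

The equation $(1+\tau^2)\omega''+(\tau^{-1}-\tau)\omega'+\omega=0$ has, for $|\tau|<1$, the solution
\[
\omega(\tau)=\sum_{k\ge0}c_k\tau^{2k}=1-\frac{\tau^2}4+\cdots,\qquad
c_{k+1}=-\Big(\frac{2k-1}{2k+2}\Big)^2c_k .
\]
The function $g=-\omega'/(\omega-\tau\omega')=\tau/2+O(\tau^3)$ is increasing near $0$. For large
$\lambda$ let $\tau_0$ be the small root of $g(\tau_0)=\lambda^{-1/2}$, and put
$m=\tau_0\lambda^{-1/2}$. Then $\lambda m\to2$ as $\lambda\to\infty$, so we may assume that
$1/\lambda<m<1$.

For $s\le mr$ set
\[
u=\frac{r\,\omega(\sqrt\lambda\,s/r)}{\omega(\tau_0)-\tau_0\omega'(\tau_0)},\qquad
a=\lambda u_r,\qquad b=-u_s .
\]
This function is smooth across $z=0$, and the equation for $\omega$ says that
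$\lambda\Delta_yu+\Delta_zu=0$, which is \eqref{e6.1}. We have
$-u_s/u_r=\sqrt\lambda\,g(\sqrt\lambda\,s/r)\in[0,1]$. So the first of the two quadratic forms is
the larger, and $\sigma\in\partial F(\nabla u)$. On $s=mr$ we have $u_r=1$ and $u_s=-1$. Hence
$u=r-s$, $a=\lambda$ and $b=1$ there.

For $mr\le s\le r$ set
\[
u=r-s,\qquad a=\frac{(\lambda+1)r^2-\gamma(r-s)^2}{2rs},\qquad b=\lambda+1-a,
\]
with the constant $\gamma$ chosen so that $a=\lambda$ on $s=mr$. Since
$(\partial_r+\partial_s)(rsa)=(\lambda+1)r$, we have
\begin{equation}\label{e6.2}
a_r+a_s=\frac{\lambda+1-a}s-\frac ar ,
\end{equation}
which is again \eqref{e6.1}. In this region the two quadratic forms are equal at $\nabla u$, and
$\sigma\in\partial F(\nabla u)$ exactly when $1\le a\le\lambda$. To check this, follow a line on
which $r-s$ is a positive constant, starting from $s=mr$, where $a=\lambda$. When $a=\lambda$ the
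right side of \eqref{e6.2} is $1/s-\lambda/r$, which is negative because $m>1/\lambda$. When $a=1$
it is $\lambda/s-1/r$, which is positive. So $a$ remains in $[1,\lambda]$.

On $r=s$ we have $a=b=(\lambda+1)/2$. Thus the extended field $\sigma$ is bounded, and away from the
origin it is continuous, piecewise smooth and divergence free. It follows that $\dv\sigma=0$ in
$\R^4$, and $u$ is a local minimizer. It is Lipschitz, even, homogeneous of degree one and not
identically zero, so it is not differentiable at the origin.
\end{proof}

\noindent{\bf Remark.} Adding $\frac12(\xi_5^2+\dots+\xi_n^2)$ to $F$ gives an example in every
dimension $n\ge4$. The graph of $u$ contains half lines in the singular direction, namely those over
the lines $r-s=\text{const}$ used above. What fails is Theorem \ref{T3.1}: since $h$ is not convex,
$u$ does not have its largest slope along these half lines.

\begin{thebibliography}{MMM}

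\bibitem[BS]{BS} H.~Brezis and M.~Sibony, {\it \'Equivalence de deux in\'equations variationnelles
et applications,} Arch. Rational Mech. Anal. 41 (1971), 254--265.

\bibitem[CE]{CE} L.~A.~Caffarelli and L.~C.~Evans, {\it Continuity of the temperature in the
two-phase Stefan problem,} Arch. Rational Mech. Anal. 81 (1983), 199--220.

\bibitem[C]{C} J.~Casado-D\'{\i}az, {\it Some smoothness results for the optimal design of a
two-composite material which minimizes the energy,} Calc. Var. Partial Differential Equations 53
(2015), 649--673.

\bibitem[CG]{CG} J.~Cheeger and D.~Gromoll, {\it The splitting theorem for manifolds of nonnegative
Ricci curvature,} J. Differential Geom. 6 (1971), 119--128.

\bibitem[CF]{CF} M.~Colombo and A.~Figalli, {\it Regularity results for very degenerate elliptic
equations,} J. Math. Pures Appl. 101 (2014), 94--117.

\bibitem[DG]{DG} E.~De Giorgi, {\it Sulla differenziabilit\`a e l'analiticit\`a delle estremali
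degli integrali multipli regolari,} Mem. Accad. Sci. Torino (3) 3 (1957), 25--43.

\bibitem[DS]{DS} D.~De Silva and O.~Savin, {\it Minimizers of convex functionals arising in random
surfaces,} Duke Math. J. 151 (2010), 487--532.

\bibitem[G]{G} E.~Giusti, {\it Direct Methods in the Calculus of Variations,} World Scientific, 2003.

\bibitem[L]{L} T.~Lacombe, {\it Average gradient localisation for degenerate elliptic equations in
the plane,} arXiv:2601.03078.

\bibitem[LL]{LL} T.~Lacombe and X.~Lamy, {\it On $C^1$ regularity for degenerate elliptic equations
in the plane,} arXiv:2407.00775.

\bibitem[LT]{LT} X.~Lamy and R.~Tione, {\it Hyperbolic regularization effects for degenerate
elliptic equations,} arXiv:2601.04753.

\bibitem[M]{M} C.~Mooney, {\it Minimizers of convex functionals with small degeneracy set,}
Calc. Var. Partial Differential Equations 59 (2020), no. 74.

\bibitem[M1]{M1} C.~Mooney, {\it Hilbert's 19th problem revisited,} arXiv:2106.02507.

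\bibitem[MT]{MT} F.~Murat and L.~Tartar, {\it Calcul des variations et homog\'en\'eisation,} in
Les m\'ethodes de l'homog\'en\'eisation: th\'eorie et applications en physique, Eyrolles, Paris,
1985, 319--369.

\bibitem[SV]{SV} F.~Santambrogio and V.~Vespri, {\it Continuity in two dimensions for a very
degenerate elliptic equation,} Nonlinear Anal. 73 (2010), 3832--3841.

\bibitem[St]{St} M.~Strunk, {\it Gradient regularity for widely degenerate elliptic partial
differential equations,} arXiv:2506.11708.

\end{thebibliography}
\end{document}
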